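\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\occ}{\widehat{\mathcal{L}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Occupation field percolation and mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study percolation for the occupation field of the planar random walk loop soup above the critical intensity $\frac12$. When $2\alpha\geq2$ is an integer, the lowest level at which a rectangle of size $N$ can be crossed is asymptotic to $\frac{2\alpha-1}{\pi}\log N$. This is the radial case of a general law for the vector-valued Gaussian free field: the crossing level of a continuous function of the field is found by moving its level sets by mean curvature. We also show that the crossing level diverges for every real $\alpha>\frac12$, which answers a question of Gao, Nolin and Qian.
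\end{abstract}

\maketitle

\section{Introduction}

The random walk loop measure on $\Z^2$ assigns the weight $k^{-1}4^{-k}$ to every rooted nearest-neighbour loop with $k\geq2$ steps. For $\alpha>0$ and $D\subsetneq\Z^2$, the loop soup $\mathcal L^D_\alpha$ is the Poisson process of loops in $D$ whose intensity is $\alpha$ times this measure. Give each visit of a loop to a vertex an independent exponential duration of mean one, and give each vertex an additional independent Gamma$(\alpha)$ time. The total time at $x$ is the \emph{occupation field} $\occ^D_\alpha(x)$. It is increasing in $D$ and additive in $\alpha$. The Gaussian free field (GFF) in $D$ is the centred Gaussian field whose covariance is the Green function $G_D$ of simple random walk. Le Jan's isomorphism \cite{LeJan} states that
\begin{equation}\label{EqLeJan}
\occ^D_{n/2}\overset{\text{law}}{=}\tfrac12|\phi|^2,
\end{equation}
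where $\phi$ is the $\R^n$-valued GFF, made of $n$ independent copies.

Lupu \cite{Lupu} proved that on the half-plane $\mathsf H=\Z\times\mathbb N^*$ the loops form an infinite cluster exactly when $\alpha>\frac12$. This is also the threshold for Brownian loops \cite{SW}. A supercritical soup therefore builds barriers at all large scales, and we ask how high these barriers are. Let $U$ be the open upper half-plane or an open square, let $D_N=NU\cap\Z^2$, and let $Q\subset U$ be a closed rectangle parallel to the axes. The \emph{crossing level} of $f:D_N\to\R$ is
\[
\Lambda_N(f):=\min_\gamma\max_{x\in\gamma}f(x),
\]
where $\gamma$ runs over the nearest-neighbour paths that join the left and right sides of $NQ$ inside $NQ$. On $NQ$ the occupation field has mean $\frac{2\alpha}{\pi}\log N+O(1)$, and its maximum has order $(\log N)^2$.

Gao, Nolin and Qian \cite{GNQ} studied such crossings in a square. They showed that the sublevel sets percolate at a constant level when $\alpha<\frac12$, and at a level $O(\log\log N)$ when $\alpha=\frac12$ (see also \cite{BGNQ}). Fang and Xu \cite{FX} then proved that at $\alpha=\frac12$ the crossing level of an inner box is tight. Less is known above $\frac12$. The work of Aru, Garban and Sep\'ulveda \cite{AGS} on the vector-valued GFF rules out percolation at levels $o((\log N)^{1/3})$ when $\alpha\geq1$. It relies on the rotation symmetry of the field, and the range $\frac12<\alpha<1$ is posed as an open question in \cite{GNQ}. For $\alpha>\frac12$ we know of no upper bound of smaller order than $(\log N)^2$. We find the order and the constant at all supercritical intensities covered by \eqref{EqLeJan}.

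\begin{thm}\label{ThmLevel}
If $2\alpha\geq2$ is an integer, then in probability
\[
\lim_{N\to\infty}\frac{\Lambda_N(\occ^{D_N}_\alpha)}{\log N}=\frac{2\alpha-1}{\pi}.
\]
\end{thm}

To first order, the crossing level is thus the mean occupation time minus the mean occupation time of the critical soup. By monotonicity it has order $\log N$ for all real $\alpha\geq1$. The factor $2\alpha-1=n-1$ is the mean curvature of the unit sphere of $\R^n$, as the next result explains.

\begin{thm}\label{ThmFlow}
Let $n\geq2$ and let $\phi$ be the $\R^n$-valued GFF in $D_N$. Let $F:\R^n\to\R$ be continuous and constant outside a compact set, and let $u$ be the viscosity solution of the level set equation of mean curvature flow,
\begin{equation}\label{EqMCF}
\partial_tu=\tfrac12|\nabla u|\dv\frac{\nabla u}{|\nabla u|},\qquad u(0,\cdot)=F.
\end{equation}
Put $h=(\frac2\pi\log N)^{1/2}$. Then $\Lambda_N(F(\phi/h))$ converges in probability to $u(1,0)$.
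\end{thm}

Informally, to decide whether $\{x:\phi(x)/h\in S\}$ percolates, one moves $\partial S$ by mean curvature up to time $1$ and checks whether the origin lies in the resulting set. The theorem remains valid when the flow develops singularities.

We expect Theorem \ref{ThmLevel} to hold for every real $\alpha>\frac12$, but we do not prove this. A different argument shows that the crossing level does diverge in this whole range.

\begin{thm}\label{ThmAll}
Let $\alpha>\frac12$. Then $\Lambda_N(\occ^{D_N}_\alpha)\to\infty$ in probability. Moreover, for every $\lambda>0$ the set $\{\occ^{\mathsf H}_\alpha>\lambda\}$ a.s.\ has an infinite connected component. This remains true after deleting all loops whose diameter exceeds some constant depending on $\alpha$ and $\lambda$.
\end{thm}

Together with \cite{FX}, this shows that the bulk crossing level is tight if and only if $\alpha\leq\frac12$.

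Here is the idea behind Theorems \ref{ThmLevel} and \ref{ThmFlow}. Reveal $\phi$ from large scales to small ones. At each vertex its norm is a Bessel process, $d|\phi|=d\psi+\frac{n-1}{2|\phi|}dt$. We show that the driving motions $\psi$ at the different vertices form, up to a small error, one scalar free field. A scalar field has long paths on which it is small at all scales simultaneously. On such a path the Bessel equation loses its noise, so that $|\phi|^2\approx(n-1)t$. Section \ref{SecScales} sets up the decomposition into scales, Section \ref{SecFlat} constructs the paths, and Section \ref{SecFlow} contains the coupling and the two proofs. Theorem \ref{ThmAll} is proved in Section \ref{SecAll}.

Several ideas come from elsewhere. Mean curvature flow was derived from majority voting on branching Brownian motion in \cite{EFP}, and was represented by diffusions without normal noise in \cite{ST}. We pass to the limit by the method of \cite{BS}. Coupling martingales through square roots of their covariances is a known device, used for instance in \cite{EMZ}. Section \ref{SecAll} combines a shift of Mermin--Wagner type with a differential inequality in the style of \cite{AG} and with the principle that most annuli around every point are typical, as in \cite{GM}.

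We will quote three general results. The first is the Russo--Seymour--Welsh theorem of \cite{KST}. For each aspect ratio there is an increasing homeomorphism $\Psi$ of $[0,1]$ with the following property. In a positively associated bond percolation invariant under the symmetries of $\Z^2$, if a rectangle of that aspect ratio is crossed the short way with probability $p$, then it is crossed the long way with probability at least $\Psi(p)$. The second is that a site percolation with a fixed range of dependence and marginals close to $1$ dominates a Bernoulli percolation with parameter close to $1$ \cite{LSS}.

The third concerns \eqref{EqMCF}; see \cite{ES,CGG,GGIS,BG}. A bounded upper semicontinuous function $v$ is a subsolution if the following holds whenever $\zeta$ is smooth and $v-\zeta$ has a strict local maximum at a point with $t>0$:
\begin{equation}\label{EqSub}
\begin{cases}
\partial_t\zeta\leq\frac12|\nabla\zeta|\dv(\nabla\zeta/|\nabla\zeta|)&\text{if }\nabla\zeta\neq0\text{ at that point},\\
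\partial_t\zeta\leq0&\text{if }\nabla\zeta=0\text{ and }\nabla^2\zeta=0\text{ at that point}.
\end{cases}
\end{equation}
If also $\sup_y(v(t,y)-F(y))\leq o(1)$ as $t\to0$ and $v(0,\cdot)\leq F$, then $v\leq u$. For continuous $f$, the solution started from $f\circ F$ is $f\circ u$.

\section{Decomposition into scales}\label{SecScales}

On $\Z^2$ we use the supremum norm. We write $B(x,\rho)$ for the closed ball and $A(x,\rho):=B(x,4\rho)\setminus B(x,\rho)$. A \emph{circuit} of an annulus is a nearest-neighbour cycle in it that surrounds its centre. A \emph{crossing} is a $*$-path in it (diagonal steps allowed) that joins its two boundaries. By duality, a set contains a circuit if and only if it meets every crossing.

Let $L=I-P$, where $P$ is the transition operator of simple random walk. Let $\phi^{(R)}$ be the massive free field on $\Z^2$, with covariance $(R^{-2}+L)^{-1}$. Throughout, $R\geq100$.

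\begin{lemma}\label{LemCompare}
Suppose that $B(x,5R)\subset D$ and $G_D(x,x)\leq\frac2\pi\log R+C_0$. The GFF $\phi$ in $D$ can be coupled with $\phi^{(R)}$ so that $\E\max_{B(x,4R)}|\phi-\phi^{(R)}|\leq C(C_0)$.
\end{lemma}

\begin{proof}
Each of the two fields is the sum of the massive field with zero boundary values in $B(x,5R)$ and an independent Gaussian remainder. By the usual Green function estimates \cite{LL}, on $B(x,4R)$ all three fields have variance $\frac2\pi\log R+O(1)$. Their increments have variance $2\mathfrak a(z-z')+O(|z-z'|/R)$, where $\mathfrak a$ is the potential kernel. So the remainders have bounded variance and increments of variance $O(|z-z'|/R)$. Dudley's bound concludes.
\end{proof}

The exploration in the next proof follows Ding and Li \cite{DL}.

\begin{lemma}\label{LemOneSided}
As $M\to\infty$, the probability that $\phi^{(R)}\leq M$ on some circuit of $A(x,R)$ tends to $1$, uniformly in $R$. The same holds for the GFF of Lemma \ref{LemCompare}.
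\end{lemma}

\begin{proof}
Take $x=0$ and $k=2\lfloor R/2\rfloor$. The frame $[-3k,3k]^2\setminus(-2k,2k)^2$ is a union of four $6k\times k$ rectangles. Explore the field from the outside of $B(0,4R)$ along nearest-neighbour paths, stopping at the vertices where it exceeds $M$. If all four rectangles have long $*$-crossings in $\{\phi^{(R)}>M\}$, the exploration does not reach $B(0,R)$. In that case, by the strong Markov property, the average of the field on $B(0,R)$ has conditional mean at least $cM$. This average has variance at most $1$, so the event has probability at most $CM^{-2}$.

The field is positively associated. Hence each long $*$-crossing has probability at most $CM^{-1/2}$, and each rectangle is crossed the short way in $\{\phi^{(R)}\leq M\}$ with probability tending to $1$. Apply \cite{KST} to the edges with both ends in this set. The four long crossings so obtained contain a circuit. The last assertion follows from Lemma \ref{LemCompare}.
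\end{proof}

Until the end of Section \ref{SecFlow} we put $\ell=\log N$, we take $N$ large, and all lengths are at most a fixed power of $N$. An event is \emph{negligible} if its probability is $O(N^{-k})$ for every $k$, uniformly in the parameters. We freely discard polynomially many negligible events. We write $a\lesssim b$ for $a\leq C(\log\ell)^Cb$, and $\|\cdot\|$ for the norm of square-summable functions on $\Z^2$.

For $s\geq0$ let $J_s=(1+sL)^{-1}$. Then $J_s=\int_0^\infty e^{-t}e^{-tsL}dt$ and $J_s^2=\int_0^\infty te^{-t}e^{-tsL}dt$. The heat kernel $p_t=e^{-tL}\delta_0$ satisfies
\[
\Big\|\Big(1+\frac{|z|^2}{1+t}\Big)\nabla^jp_t\Big\|\leq C(1+t)^{-(1+j)/2},\qquad j=0,1.
\]
With $\rho=\max(\sqrt s,1)$ and $\omega(z)=1+|z-x|/\rho$, it follows that
\begin{equation}\label{EqKernel}
\|\omega^2J_s\delta_x\|+\|\omega^2J_s^2\delta_x\|+\rho\|\omega^2\nabla J_s^2\delta_x\|\leq C/\rho.
\end{equation}
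Let $K_s$ be obtained from $J_s$ by setting its kernel to zero at distances larger than $\ell^2\rho$. The discarded mass is $O(e^{-c\ell^2})$. In particular $K_s$ is self-adjoint and invertible, and
\begin{equation}\label{EqInverse}
\|K_s^{-1}f\|\leq2\|(1+sL)f\|.
\end{equation}

A \emph{noise} is a family $(W_s(x))_{s\geq0,\,x\in\Z^2}$ of independent standard Brownian motions, scalar or vector-valued. Its \emph{field} between the scales $r\leq R$ is
\[
\varphi_{r,R}:=\int_{r^2}^{R^2}K_s\,dW_s.
\]
We have $\int_0^{R^2}J_s^2ds=(R^{-2}+L)^{-1}$. So, off a negligible event, $\varphi_{0,R}$ is within $1/N$ of a copy of $\phi^{(R)}$ on any box we consider.

For $\sigma\in\{2,4,8,\dots\}$ let $I_\sigma=[\sigma,2\sigma]$, and let $I_1=[0,2]$. Define $Y_\sigma(x)$ as the least number such that
\[
|\varphi_{r,r'}(z)|\leq Y_\sigma(x),\qquad
|\varphi_{r,r'}(z)-\varphi_{r,r'}(z')|\leq Y_\sigma(x)\Big(\frac{|z-z'|}{\sigma}\Big)^{1/4}
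\]
for all $r\leq r'$ in $I_\sigma$ and all $z,z'\in B(x,\ell^9\sigma)$. It depends only on the noise in $B(x,\ell^{10}\sigma)$.

\begin{lemma}\label{LemBands}
For all $z$, $\sigma$ and $\lambda>0$,
\[
\PP\Big(\max_{x\in B(z,\sigma)}Y_\sigma(x)>\lambda\Big)\leq C\ell^{18}e^{-c\lambda^2}.
\]
Off a negligible event, $\sum_{\sigma\leq R}Y_\sigma(x)^2\leq\ell\log^2\ell$.
\end{lemma}

\begin{proof}
For $r\leq r'$ in $I_\sigma$, \eqref{EqKernel} gives $\Var\varphi_{r,r'}(z)\leq C(r'-r)/\sigma$. Plancherel's formula gives $\|J_s\delta_z-J_s\delta_{z'}\|^2\leq C|z-z'|\rho^{-3}$, hence $\Var(\varphi_{r,r'}(z)-\varphi_{r,r'}(z'))\leq C|z-z'|/\sigma$. By chaining and Gaussian concentration, the $\frac14$-H\"older norm in the variables $(z,r,r')/\sigma$ has Gaussian tails on each box of radius $2\sigma$. We need $C\ell^{18}$ such boxes. This proves the first bound and shows that $\E e^{c'Y_\sigma(x)^2}\leq C\ell^{18}$. The $O(\ell)$ variables $Y_\sigma(x)$ are independent, so the second bound follows from Markov's inequality.
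\end{proof}

Given $R$, we call $x$ \emph{tame} if $Y_\sigma(x)\leq\ell^{0.45}$ for all $\sigma\leq R$. For $1\leq\rho\leq R$ put
\[
Z_\rho(x):=\sum_{\rho\ell^{-6}\leq\sigma\leq R}\min\{1,(\rho/\sigma)^{1/4}\}\,Y_\sigma(x).
\]
Summing over the intervals $I_\sigma$, we get for $\rho=\max(r,1)$ and $z,z'\in B(x,\ell^4\rho)$
\begin{equation}\label{EqHolder}
|\varphi_{r,R}(z)-\varphi_{r,R}(z')|\leq2Z_\rho(x)\,(|z-z'|/\rho)^{1/4}.
\end{equation}
The weights in $Z_\rho$ have sum $O(\log\ell)$, both over $\sigma$ and over any sequence $(\rho_i)$ with $\rho_{i+1}\geq2\rho_i$. By Cauchy--Schwarz and Lemma \ref{LemBands}, off a negligible event,
\begin{equation}\label{EqZ}
\sum_iZ_{\rho_i}(x)^2\lesssim\ell,\qquad
\int_1^RZ_\rho(x)^2\frac{d\rho}{\rho}\lesssim\ell,\qquad
Z_\rho(x)\lesssim\ell^{0.45}\ \text{ if $x$ is tame}.
\end{equation}

\section{Flat circuits}\label{SecFlat}

In this section $\psi_{r,R}$ is the field of a scalar noise $W'$, and $Z_\rho$ refers to this field. We extend lattice functions to the plane by linear interpolation on a fixed triangulation of the faces.

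\begin{lemma}\label{LemCurve}
Let $x\in\Z^2$ and $1\leq\rho\leq R$. Off a negligible event there is a simple closed curve $\Gamma(x,\rho)$ around $x$, contained in $\{2\rho\leq|z-x|\leq3\rho\}$, on which
\[
|\psi_{0,R}-\psi_{\rho,R}(x)|\leq CZ_\rho(x)+2\log^2\ell.
\]
\end{lemma}

\begin{proof}
By \eqref{EqHolder} it is enough to bound $|\psi_{0,\rho}|$ on the curve. If $\rho<\ell^5$, then $|\psi_{0,\rho}|\leq Z_\rho(x)$ on $B(x,4\rho)$ and any curve works. Otherwise put $r=\rho\ell^{-5}$ and $\kappa=\log^2\ell$. Since $|\psi_{r,\rho}|\leq Z_\rho(x)$ on $B(x,4\rho)$, we need a curve on which $|\psi_{0,r}|\leq2\kappa$.

Let $r'=\lceil\rho\ell^{-2}\rceil$. Call $z\in r'\Z^2$ open if $\psi_{0,r}\leq\kappa$ on a circuit of $A(z,r')$. Lemma \ref{LemBands} gives $\E\max_{B(z,4r')}|\psi_{r,r'}|\leq C(\log\ell)^{3/2}$. By Lemma \ref{LemOneSided} applied to $\psi_{0,r'}$, each site is therefore open with probability tending to $1$. The range of dependence is bounded in units of $r'$. A $*$-path of diameter $\rho/4$ in $\{\psi_{0,r}>\kappa\}$ yields a $*$-path of $c\ell^2$ closed sites. By \cite{LSS} and path counting, the existence of such a path in $B(x,4\rho)$ is negligible. The same applies to $-\psi$.

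So $\psi_{0,r}\geq-\kappa$ on a circuit of $\{2.1\rho\leq|z-x|\leq2.4\rho\}$, and $\psi_{0,r}\leq\kappa$ on a circuit of $\{2.6\rho\leq|z-x|\leq2.9\rho\}$. Let $f=2\kappa$ on $B(x,2.5\rho)$ and $f=-2\kappa$ at the other vertices. Then $\psi_{0,r}+f$ is positive on the first circuit, negative on the second, and a.s.\ nonzero at every vertex. Its zero set contains a simple closed curve separating the two circuits. On this curve $|\psi_{0,r}|=|f|\leq2\kappa$.
\end{proof}

These curves may pass through vertices that are not tame. We remove such vertices by successive detours. For later use we also avoid a sparse family of further obstacles.

\begin{proposition}\label{PropFlat}
Let $W$ be a second noise, coupled with $W'$ in any way. Let $(\mathcal D_x)_{x\in\Z^2}$ be events that are either all empty or have the following properties for some $1\leq r\leq Re^{-2\ell^{0.8}}$: each $\mathcal D_x$ is determined by $W$ in $B(x,\ell^{10}r)$, and
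\[
\PP\Big(\bigcup_{x\in B(z,r)}\mathcal D_x\Big)\leq e^{-\ell^{0.82}}\quad\text{for all }z.
\]
Then, with probability at least $1-e^{-\ell^{0.86}}$, there is a circuit of $A(0,R)$ such that each of its vertices $x$ is tame for both noises, $\mathcal D_x$ does not occur, and
\[
\sup_{0\leq\rho\leq R}|\psi_{\rho,R}(x)|\leq\ell^{0.46}.
\]
\end{proposition}

\begin{proof}
Say that $x$ has a \emph{defect} of scale $\sigma$ if $Y_\sigma(x)>\ell^{0.45}$ for one of the noises, and a defect of scale $r$ if $\mathcal D_x$ occurs. Put $M=e^{\ell^{0.8}}$ and $R_j=RM^{-j}$. Let $j_*$ be the least $j\geq0$ with $R_{j+2}<1$, so that $j_*\leq C\ell^{0.2}$. By Lemma \ref{LemBands}, outside an event of probability $C\ell^{19}M^4e^{-c\ell^{0.9}}$ there is no defect of scale in $(R_2,R]$ in $B(0,4R)$. We assume this. All other events that we discard are negligible.

\emph{Choice of annuli.} Fix $1\leq j\leq j_*$ and $x\in B(0,4R)$. Consider the radii $\rho=8^iR_j\leq R_jM^{1/2}$, $i\geq0$. There are at least $c\ell^{0.8}$ of them. Call $\rho$ clean if $A(x,\rho)$ has no defect of scale in $(R_{j+2},R_{j+1}]$.

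For either noise, the events that it creates such a defect in $A(x,\rho)$ are independent for different $\rho$, because $\ell^{10}R_{j+1}\ll R_j$. Each has probability at most $C\ell M^5e^{-\ell^{0.82}}\leq e^{-\ell^{0.81}}$. The probability that $\ell^{1/2}$ of them occur is at most $2^\ell e^{-\ell^{1.31}}$. So all but $2\ell^{1/2}$ of the radii are clean. By \eqref{EqZ}, the number of radii with $Z_\rho(x)>\ell^{0.2}$ is $\lesssim\ell^{0.6}$. Hence we can choose a clean radius with $Z_\rho(x)\leq\ell^{0.2}$. Let $\Gamma_j(x)$ be the corresponding curve of Lemma \ref{LemCurve}. The oscillation of $\psi_{0,R}$ on it is at most $C\ell^{0.2}$.

\emph{Detours.} Generation $0$ consists of the curve $\Gamma(0,R)$, on which $|\psi_{0,R}|\lesssim\ell^{0.45}$. The children of a curve of generation $j<j_*$ are the curves $\Gamma_{j+1}(x)$, for all vertices $x$ within distance $1$ of it. A child surrounds a point of its parent and has smaller diameter, so the two intersect. It follows that on generation $j_*$
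\begin{equation}\label{EqLast}
|\psi_{0,R}|\lesssim\ell^{0.45}+j_*\ell^{0.2}\lesssim\ell^{0.45}.
\end{equation}
Every crossing of $A(0,R)$ meets $\Gamma(0,R)$. A crossing that meets a curve of generation $j<j_*$ enters the interior of one of its children, and so meets that child. By duality, the vertices within distance $1$ of generation $j_*$ contain a circuit $\gamma$.

A vertex of $\gamma$ is within $CR_jM^{-1/2}+1$ of a curve of generation $j$, for each $j\leq j_*$. It therefore lies in the annulus $A(\cdot,\rho)$ of that curve. Consequently it has no defect of any scale.

\emph{Intermediate scales.} By tameness, \eqref{EqHolder} and \eqref{EqZ}, the bound \eqref{EqLast} holds on $\gamma$ as well. Let $x\in\gamma$ and let $1\leq\rho\leq R/4$ be a power of $2$. The circuit $\gamma$ meets $\Gamma(x,\rho)$. Lemma \ref{LemCurve} at an intersection point gives $|\psi_{\rho,R}(x)|\lesssim\ell^{0.45}$. Tameness extends this bound to all $\rho\in[0,R]$.
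\end{proof}

\section{Mean curvature flow}\label{SecFlow}

Let $W$ be an $\R^{n+1}$-valued noise, and let $\varphi_{r,R}$ denote the first $n$ coordinates of its field. The last coordinate will only serve to extend a unit normal to all of $\R^n$. Define the clock
\[
\tau(s):=h^{-2}\int_0^s\|K_{s'}\delta_0\|^2ds',\qquad\text{so that}\qquad\tau(R^2)=\frac{\log R+O(1)}{\ell}.
\]
Given $R$ and $y\in\R^n$, put $X_s(x):=y+h^{-1}\varphi_{\sqrt s,R}(x)$. All filtrations and It\^o integrals run in the direction of decreasing $s$. For each $x$, the process $X(x)$ is a Brownian motion started from $y$ and run with the clock $\tau(R^2)-\tau(s)$.

We want to compare the normal component of $X$ with a scalar field. Projecting the noise at each vertex would leave an error of order $1/h$ per scale. At exceptional vertices these errors could add up to order $h$, which is too much. A polar decomposition removes this first order term.

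\begin{lemma}\label{LemCoupling}
Let $0\leq r\leq R$. Let $\mathbf n(t,\cdot)$, for $\tau(r^2)\leq t\leq\tau(R^2)$, be a continuous family of maps from $\R^n$ to the unit sphere of $\R^{n+1}$, whose first two derivatives are bounded by a constant. There is a scalar noise $W'$, with field $\psi$, such that off a negligible event every $x\in B(0,4R)$ that is tame for $W$ satisfies
\[
\sup_{r^2\leq s\leq R^2}\bigg|\int_s^{R^2}\mathbf n(\tau(s'),X_{s'}(x))\cdot(K_{s'}dW_{s'})(x)-\psi_{\sqrt s,R}(x)\bigg|\leq\ell^{0.499}.
\]
\end{lemma}

\begin{proof}
Put $\eta=\ell^{-1/50}$ and $\rho=\max(\sqrt s,1)$. Let $\widetilde X_s$ be $X_s$ convolved twice with the uniform distribution on $B(0,\lfloor\eta\rho\rfloor)$, and let $\nu_s(z)=\mathbf n(\tau(s),\widetilde X_s(z))$. We drop the index $s$ when no confusion can arise.

\emph{The noise $W'$.} For square-summable $f:\Z^2\to\R^{n+1}$ put $Vf=K^{-1}(\nu\cdot Kf)$. Since $|\nu|=1$,
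\[
VV^*=K^{-1}\Big(\sum_i\nu_iK^2\nu_i\Big)K^{-1}=I-K^{-1}EK^{-1},
\]
where $E$ has kernel $E(z,x)=\frac12|\nu(z)-\nu(x)|^2K^2(z,x)$. The middle expression shows that $VV^*$ is bounded and invertible. Let $S=(VV^*)^{1/2}$ and $O=S^{-1}V$. Then $O$ is adapted and $OO^*=I$. By L\'evy's characterisation, $dW'_s=O_s\,dW_s$ defines the increments of a scalar noise on $[r^2,R^2]$. We complete it with independent increments.

Fix $x$. We have $KVf=\nu\cdot Kf$. So the martingale $\int\nu(x)\cdot(K\,dW)(x)-\int(K\,dW')(x)$ has quadratic variation density $\|(S-I)K\delta_x\|^2$. Since $|a-1|\leq|a^2-1|$ for $a\geq0$, the spectral theorem and \eqref{EqInverse} give
\begin{equation}\label{EqPolar}
\|(S-I)K\delta_x\|\leq\|(S^2-I)K\delta_x\|=\|K^{-1}E\delta_x\|\leq2\|(1+sL)E\delta_x\|.
\end{equation}

\emph{Size of the error.} Suppose that $x$ is tame, and put $\eps_s=Z_\rho(x)/h$, with $Z$ now referring to $W$. By \eqref{EqZ},
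\begin{equation}\label{EqEps}
\sup_s\eps_s^2\lesssim\ell^{-0.1},\qquad\int_0^{R^2}\eps_s^2\,\frac{ds}{\rho^2}\lesssim1.
\end{equation}
By \eqref{EqHolder} and the smoothing, on $B(x,\ell^3\rho)$ we have
\[
|\nu-\nu(x)|\leq C\eps\omega,\qquad|\nabla\nu|\leq\frac{C\eps}{\eta\rho},\qquad|L\nu|\leq\frac{C\eps}{(\eta\rho)^2}.
\]
Hence $q=\frac12|\nu-\nu(x)|^2$ satisfies $q+\rho|\nabla q|+\rho^2|Lq|\leq C\eta^{-2}\eps^2\omega^2$ on that box. Up to an error $O(e^{-c\ell^2})$, we may replace $E\delta_x$ by $qw$ in \eqref{EqPolar}, where $w=J_s^2\delta_x$, and restrict the norm to the box. The discrete product rule reads
\[
(1+sL)(qw)=q\,J_s\delta_x+s\,w\,Lq-\frac s4\sum_{e}\nabla_eq\,\nabla_ew,
\]
with $e$ running over the four unit vectors. By \eqref{EqKernel}, its norm is at most $C\eta^{-2}\eps^2/\rho$. By \eqref{EqEps}, the total quadratic variation of the martingale is $\lesssim\eta^{-4}\ell^{-0.1}=\ell^{-0.02}$.

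It remains to replace $\nu(x)$ by $\mathbf n(\tau,X(x))$. By \eqref{EqHolder} they differ by at most $C\eta^{1/4}\eps$. This contributes a second martingale, with quadratic variation $\lesssim\eta^{1/2}=\ell^{-0.01}$.

So, when $x$ is tame, the continuous martingale in the statement has quadratic variation at most $\ell^{-0.005}$. The probability that it has such a small quadratic variation and yet reaches $\pm\ell^{0.499}$ is at most $2\exp(-\ell^{1.003}/2)$, which is negligible.
\end{proof}

Fix $F$ as in Theorem \ref{ThmFlow}. For $t\geq0$ and $R=100N^t$, let $v_N(t,y)$ be the infimum of the numbers $\lambda$ such that
\[
\PP\big(F(y+\varphi_{0,R}/h)\leq\lambda\text{ on some circuit of }A(0,R)\big)\geq1-e^{-\ell^{0.85}}.
\]
The functions $v_N(t,\cdot)$ are uniformly bounded and share the modulus of continuity of $F$. Therefore
\[
v(t,y):=\limsup_{N\to\infty,\ t'\to t}v_N(t',y)
\]
is bounded and upper semicontinuous. A \emph{smooth flow} is a smooth family of compact embedded hypersurfaces of $\R^n$, without boundary, whose normal velocity is half their mean curvature vector. Under a smooth flow the squared radius of a sphere decreases at rate $n-1$.

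\begin{proposition}\label{PropAvoid}
Let $(\Sigma_t)_{a\leq t\leq b}$ be a smooth flow and let $y\in\Sigma_b$. If $0=a\leq b$, then $v(b,y)\leq\max_{\Sigma_0}F$. If $0<a<b$, then $v(b,y)\leq\max_{\Sigma_a}v(a,\cdot)$.
\end{proposition}

\begin{proof}
Extend the flow slightly beyond $b$. Let $t_N\to b$ and $R=100N^{t_N}$, and define $r$ by $\tau(r^2)=a$. The signed distance $d(t,\cdot)$ to $\Sigma_t$ is smooth on $\{|d|<3d_0\}$ for some $d_0>0$. The law of motion says that $\partial_td=\frac12\Delta d$ on $\Sigma_t$. Hence
\[
|\tfrac12\Delta d-\partial_td|\leq C|d|\quad\text{on }\{|d|\leq d_0\}.
\]
Let $\mathbf n=(\cos\vartheta(d)\,\nabla d,\ \sin\vartheta(d))$, where $\vartheta$ is smooth, vanishes on $[-d_0,d_0]$ and equals $\pi/2$ outside $[-2d_0,2d_0]$. Take $W'$ from Lemma \ref{LemCoupling}. Then take a circuit $\gamma$ from Proposition \ref{PropFlat}, with events $\mathcal D_x$ specified below.

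Let $x\in\gamma$. Until $|d(\tau(s),X_s(x))|$ reaches $d_0$, It\^o's formula gives
\[
d(\tau(s),X_s(x))=d(\tau(R^2),y)+\frac1h\int_s^{R^2}\mathbf n\cdot(K\,dW)(x)+\int_s^{R^2}(\tfrac12\Delta d-\partial_td)\,d\tau.
\]
The first term on the right tends to $0$. The second is at most $(\ell^{0.46}+\ell^{0.499})/h=o(1)$ in absolute value. By Gronwall's lemma the value $d_0$ is never reached, and
\begin{equation}\label{EqOnSurface}
\max_{x\in\gamma}\operatorname{dist}\big(y+\varphi_{r,R}(x)/h,\ \Sigma_a\big)=o(1),
\end{equation}
with a deterministic error term. This holds with probability at least $1-e^{-\ell^{0.85}}$. If $a=0$, then $r=0$; we take the $\mathcal D_x$ empty, and the first assertion follows.

Suppose that $0<a<b$. Then $r=100N^{a_N}$ with $a_N\to a$. Fix $\lambda>\max_{\Sigma_a}v(a,\cdot)$ and a finite $\eps$-net $(y_i)$ of $\Sigma_a$. For large $N$ we have $v_N(a_N,y_i)<\lambda$ for all $i$. Write $[x]$ for a point of $\lfloor r/2\rfloor\Z^2$ nearest to $x$. Let $\mathcal D_x$ be the event that, for some $i$, no circuit of $A([x],r)$ satisfies $F(y_i+\varphi_{0,r}/h)\leq\lambda$. The union of these events over a box of radius $r$ has probability at most $Ce^{-\ell^{0.85}}$, so they are admissible in Proposition \ref{PropFlat}.

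Let $x\in\gamma$. By tameness and \eqref{EqHolder}, $\varphi_{r,R}$ oscillates by $o(h)$ on $B(x,5r)$. By \eqref{EqOnSurface}, there is an $i$ such that $|y+\varphi_{r,R}/h-y_i|\leq2\eps$ on this box. Since $\mathcal D_x$ does not occur, some circuit of $A([x],r)$ satisfies
\[
F(y+\varphi_{0,R}/h)\leq\lambda+\sup_{|y'-y''|\leq2\eps}|F(y')-F(y'')|.
\]
Every crossing of $A(0,R)$ meets $\gamma$, and hence meets one of these small circuits. By duality the last bound holds on a circuit of $A(0,R)$. Now let $\eps\to0$ and $\lambda\downarrow\max_{\Sigma_a}v(a,\cdot)$.
\end{proof}

\begin{lemma}\label{LemVisc}
We have $v\leq u$.
\end{lemma}

\begin{proof}
A sphere of radius $\sqrt{nt}$ has radius $\sqrt t$ after a time $t$. Placing it so that it then contains $y$, Proposition \ref{PropAvoid} gives $v(t,y)\leq\max\{F(y'):|y'-y|\leq2\sqrt{nt}\}$. Small spheres through $y$ give $v(0,y)\leq F(y)$. So it is enough to check \eqref{EqSub}. Let $v-\zeta$ have a strict local maximum at $(t_0,y_0)$, with $t_0>0$ and $v(t_0,y_0)=\zeta(t_0,y_0)=\lambda$.

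Suppose that $\nabla\zeta=0$, $\nabla^2\zeta=0$ and $\partial_t\zeta>0$ at this point. Using the same spheres between the times $t_0-\eps$ and $t_0$, we get $\lambda\leq\lambda-\eps\,\partial_t\zeta+O(\eps^{3/2})$, which is impossible.

Suppose next that $\nabla\zeta\neq0$ and $\partial_t\zeta>\frac12|\nabla\zeta|H$, where $H=\dv(\nabla\zeta/|\nabla\zeta|)(t_0,y_0)$. In a small neighbourhood of $y_0$, choose a compact smooth embedded hypersurface $\Sigma\subset\{\zeta(t_0,\cdot)\leq\lambda\}$ that agrees with $\{\zeta(t_0,\cdot)=\lambda\}$ near $y_0$. There is a vector
\[
z_\eps=\frac{\eps H}{2}\,\frac{\nabla\zeta}{|\nabla\zeta|}(t_0,y_0)+o(\eps)
\]
such that the flow started from $\Sigma+z_\eps$ at time $t_0-\eps$ contains $y_0$ at time $t_0$. For $y\in\Sigma$ in a fixed small open neighbourhood of $y_0$, Taylor's formula gives
\[
v(t_0-\eps,y+z_\eps)\leq\zeta(t_0-\eps,y+z_\eps)<\lambda
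\]
when $\eps$ is small. The rest of $\Sigma$ is compact, and there $v(t_0,\cdot)<\lambda$ because the maximum is strict. By upper semicontinuity, $v(t_0-\eps,\cdot)<\lambda$ on all of $\Sigma+z_\eps$ for small $\eps$. This contradicts Proposition \ref{PropAvoid}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmFlow}]
Take $R=cN$, with $c$ so small that $10R$ is less than the sides of $NQ$ and $B(x,5R)\subset D_N$ for $x\in NQ$. Cover $NQ$ by a bounded number of boxes $B(x,R)$ with $x\in NQ$. Let $\eps>0$. By Lemmas \ref{LemVisc} and \ref{LemCompare}, with probability tending to $1$ each annulus $A(x,R)$ has a circuit on which $F(\phi/h)\leq u(1,0)+\eps$. The same argument for $-F$, whose solution is $-u$, gives circuits on which $F(\phi/h)\geq u(1,0)-\eps$.

Every $*$-path joining opposite sides of $NQ$ meets circuits of both kinds. For left-right paths this gives $\Lambda_N\geq u(1,0)-\eps$. For top-bottom paths it gives $\Lambda_N\leq u(1,0)+\eps$, by duality.
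\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmLevel}]
Let $n=2\alpha$ and $F(y)=\min(|y|^2,n)$. Then $u(t,y)=\min(|y|^2+(n-1)t,\,n)$, so $\Lambda_N(|\phi|^2)/h^2\to n-1$. Now use \eqref{EqLeJan} and $h^2=\frac2\pi\log N$.
\end{proof}

\section{Intensities above one half}\label{SecAll}

Fix $\alpha>\frac12$ and $\lambda>0$. The occupation field is the sum of $\frac12\phi^2$, for a scalar GFF $\phi$, and the occupation field of an independent soup of intensity $\alpha-\frac12$. A large shift of $\phi$ destroys low crossings. We will spread this shift over many scales and show that the extra loops pay for it.

A \emph{cell} is a pair $b=(x,\rho)$ with $x\in\Z^2$ and $\rho\geq100$. We put
\[
U_b=B(x,20\rho),\qquad V_b=U_b\setminus B(x,2\rho),\qquad A_b=A(x,3\rho).
\]
A GFF in a domain containing $V_b$ is the sum of a GFF $\phi^{V_b}$ in $V_b$ and an independent field $\mathfrak h$ that is harmonic in $V_b$. As in Lemma \ref{LemCompare}, the increments of $\mathfrak h$ on $A_b$ have variance $O(|z-z'|/\rho)$. So its oscillation $O_b$ on $A_b$ satisfies
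\begin{equation}\label{EqOsc}
\E O_b^2\leq C.
\end{equation}

Consider the nearest-neighbour paths that have their endpoints outside $U_b$, have all other vertices in $U_b$, and visit $B(x,12\rho)$. Give such a path with $k$ steps the weight $4^{-k}$. The total weight $c_b$ is the capacity of $B(x,12\rho)$ in $U_b$, and it lies between two positive constants. A \emph{$b$-excursion} is a sample from the normalised weights, with exponential durations at its visits to $U_b$. Let $\beta_b^q$ be the total occupation field of $q$ independent $b$-excursions. By the generalised second Ray--Knight theorem \cite{EKMRS}, if $\mathsf q$ is an independent Poisson variable of mean $c_bt^2/2$, then
\begin{equation}\label{EqRK}
\tfrac12(\phi^{U_b})^2+\beta_b^{\mathsf q}\overset{\text{law}}{=}\tfrac12(\phi^{U_b}+t)^2\quad\text{on }A_b.
\end{equation}
We call a function $f$ \emph{$(H,q)$-blockable at $b$} if, with probability at least $\frac12$ over $\beta_b^q$, there is no crossing of $A_b$ on which $\beta_b^q\leq H$ and $f$ oscillates by at most $H$.

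\begin{lemma}\label{LemBlock}
For each $H$, the probability that $\phi^{V_b}$ is $(H,q)$-blockable at $b$ tends to $1$ as $q\to\infty$, uniformly in $b$.
\end{lemma}

\begin{proof}
By Markov's inequality, it is enough to show that such a crossing is unlikely under the joint law. Let $\eps>0$ and write $\phi^{U_b}=\phi^{V_b}+\mathfrak h$. By \eqref{EqOsc} and Lemma \ref{LemOneSided}, there is an $M$ such that, with probability at least $1-\eps$, we have $O_b\leq M$ and $A_b$ has a circuit with $\phi^{U_b}\leq M$ and one with $\phi^{U_b}\geq-M$. On this event a crossing of the forbidden kind satisfies
\[
\tfrac12(\phi^{U_b})^2+\beta_b^q\leq H':=\tfrac12(2M+H)^2+H.
\]
Take $t>M+\sqrt{2H'}$. With probability at least $1-\eps$, the right side of \eqref{EqRK} exceeds $H'$ on a circuit. Finally take $q$ with $\PP(\mathsf q>q)\leq\eps$. The crossing then has probability at most $3\eps$.
\end{proof}

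Let $m$ be a large integer, let $R\geq1600\cdot4^m$ be a power of $2$, and let $\phi$ be the scalar GFF in $D=B(0,10R)$. Put $\rho_k=2^{-k-4}R$. From now on we use only the cells
\[
b=(x,\rho_k),\qquad0\leq k\leq2m,\qquad x\in\rho_k\Z^2\cap B(0,6R),
\]
and we call $k$ the level of $b$. There are at most $C16^m$ cells. Independently of $\phi$ and of each other, give each cell a Poisson number $\mathsf n_b$ of $b$-excursions, with mean $p$. Let $\beta$ be the total occupation field of all these excursions.

\begin{lemma}\label{LemDom}
There is a $p_0\in(0,1]$, depending only on $\alpha$, such that $\occ^D_\alpha$ stochastically dominates $\frac12\phi^2+\beta$ when $p=p_0$.
\end{lemma}

\begin{proof}
For $b=(x,\rho)$, consider the unrooted loops in $B(x,30\rho)$ that contain exactly one $b$-excursion. Those containing a given excursion with $k$ steps from $z$ to $z'$ have total mass
\[
4^{-k}\,G_{B(x,30\rho)\setminus B(x,12\rho)}(z',z)\geq c\,4^{-k}.
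\]
These loops have diameter comparable to $\rho$, so each loop belongs to boundedly many such classes. By Poisson thinning, $\mathcal L^D_{\alpha-1/2}$ contains disjoint independent families of loops that supply the required excursions. The remaining intensity $\frac12$ supplies $\frac12\phi^2$.
\end{proof}

For $b=(x,\rho)$ let $\theta_b(z)=\prod_{i=1}^2(1-|z_i-x_i|/\rho)_+$. Let $\Theta$ be the sum of the $\theta_b$ over the cells of level $0$ with $|x|\leq5R$. Then $0\leq\Theta\leq1$, and $\Theta=1$ on $A(0,R)$. A \emph{chain} is a sequence of cells $(x_k,\rho_k)_{0\leq k\leq2m}$ with $|x_0|\leq5R$ and $|x_{k+1}-x_k|\leq\rho_{k+1}$. Given $H$, $q$ and $t$, we call $b$ \emph{good} if $\mathsf n_b\leq q$ and $\phi+t\Theta$ is $(H,q)$-blockable at $b$.

\begin{lemma}\label{LemChains}
Given $H$ and $t_0$, there is a $q$ such that the following holds for all large $m$, all $t\in[0,t_0]$ and all $p\leq1$. With probability at least $1-1000^{-m}$, every chain has at least $m/20$ good cells with level in $[0,m)$ and at least $m/20$ good cells with level in $[m,2m)$.
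\end{lemma}

\begin{proof}
Fix a chain and one of the two ranges. Keep the levels divisible by $5$; there are at least $m/6$ of them. Since $|x_j-x_k|<\rho_k$ for $j>k$, the corresponding sets $V_b$ are disjoint and not adjacent. So $\phi$ is a sum of independent fields $\phi^{V_b}$ and a field $\mathfrak h$ that is harmonic in each $V_b$.

By the interior gradient estimate, $O_b^2$ is at most $C$ times the Dirichlet energy of $\mathfrak h$ in $V_b$. Thus $(\sum_bO_b^2)^{1/2}$ is a $C$-Lipschitz function of $\phi$ for the Dirichlet norm. Its mean is at most $C\sqrt m$ by \eqref{EqOsc}. For large $M$, Gaussian concentration shows that more than $m/20$ of the $O_b$ exceed $M$ with probability at most $e^{-cM^2m}$.

A cell with $O_b\leq M$ is good provided that $\mathsf n_b\leq q$ and $\phi^{V_b}$ is $(H+M+t_0,q)$-blockable. These last requirements are independent for different cells. By Lemma \ref{LemBlock} they fail with probability at most $\eps$ when $q$ is large. They then fail more than $m/20$ times with probability at most $2^m\eps^{m/20}$. There are at most $C81^m$ chains, so it suffices to choose first $M$ and then $q$.
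\end{proof}

\begin{proposition}\label{PropFinite}
The probability that $\occ^{B(0,10R)}_\alpha\leq\lambda$ on some crossing of $A(0,R)$ tends to $0$ as $R\to\infty$ along the powers of $2$.
\end{proposition}

\begin{proof}
Put $a=\sqrt{2\lambda}$ and $H=(a+2)^2$. Let $\Psi$ be nonincreasing and Lipschitz, equal to $1$ on $[0,a]$ and to $0$ on $[a+1,\infty]$. Define
\[
g=\Psi\Big(\min_\gamma\max_\gamma\sqrt{(\phi+t\Theta)^2+2\beta}\Big),\qquad\Phi(p,t)=\E g,
\]
where $\gamma$ runs over the crossings of $A(0,R)$. For $b=(x,\rho)$, define $g_b\leq g$ in the same way, using only the crossings that avoid $B(x,\rho)$. By Lemma \ref{LemDom} we must show that $\Phi(p_0,0)$ is small.

Let $\eps>0$. By Lemma \ref{LemOneSided}, there is a $t_0$, independent of $m$ and $R$, such that $\Phi(p,t_0)\leq\eps$ for all $p$. Take $q$ from Lemma \ref{LemChains}. We claim that for $p_0/2\leq p\leq p_0$ and $0\leq t\leq t_0$,
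\begin{equation}\label{EqDiff}
|\partial_t\Phi|\leq Cm^{-1/15}(1-\partial_p\Phi),
\end{equation}
with $C$ independent of $m$ and $R$. The function $\Phi$ takes values in $[0,1]$ and is nonincreasing in $p$. Integrating \eqref{EqDiff} over $p$ and $t$ therefore gives $\Phi(p_0,0)\leq\eps+C'm^{-1/15}$, which proves the proposition.

\emph{The effect of the excursions.} Let $\mathcal G_b$ be the set of functions that are $(H,q)$-blockable at $b$. Using the supremum distance on $A_b$, put
\[
\chi_b=\mathbf 1_{\mathsf n_b\leq q}\,\big(1-\operatorname{dist}(\phi+t\Theta,\mathcal G_b)\big)_+.
\]
Then $\chi_b=1$ on good cells, and $\chi_b$ is $1$-Lipschitz in $\phi$ for the supremum norm.

Suppose that $\chi_b>0$ and add $q$ fresh $b$-excursions. By the choice of $H$, with probability at least $\frac12$ the square root in the definition of $g$ then reaches $a+1$ on every crossing of $A_b$. A crossing of $A(0,R)$ that visits $B(x,\rho)$ contains a crossing of $A_b$. So in that case the new value of $g$ is at most $g_b$. Writing $\Delta_{b,j}=\E[g\mid\mathsf n_b=j]-\E[g\mid\mathsf n_b=j+1]\geq0$, we obtain
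\begin{equation}\label{EqRusso}
\begin{split}
\sum_b\E[(g-g_b)\mathbf 1_{\chi_b>0}]&\leq2\sum_b\sum_{j<2q}\Delta_{b,j}\\
&\leq C\sum_b\sum_{j\geq0}\PP(\mathsf n_b=j)\Delta_{b,j}=-C\,\partial_p\Phi.
\end{split}
\end{equation}

\emph{Splitting the shift.} Let $s_k=m^{-2/3}$ for $k<m$, and $s_k=1$ for $m\leq k<2m$. Starting from $\Theta_0=\Theta$, define for the cells $b=(x,\rho_k)$ of level $k<2m$
\[
w_b=s_k\chi_b\Theta_k(x),\qquad\Theta_{k+1}=\Theta_k-\sum_{b\text{ of level }k}w_b\theta_b.
\]
At level $2m$ put $w_b=\Theta_{2m}(x)$. Each $\Theta_k$ is bilinear on the squares of $\rho_k\Z^2$, so $\Theta_k=\sum_x\Theta_k(x)\theta_{(x,\rho_k)}$. It follows that $\Theta=\sum_bw_b\theta_b$. It also follows that $\Theta_k(x)$ is a combination of products
\[
\prod_{j<k}(1-s_j\chi_{b_j})
\]
along chains $(b_j)$, with deterministic nonnegative coefficients of sum at most $1$.

Write $\partial_b$ for the derivative with respect to $\phi$ in the direction $\theta_b$. Put $\xi_b=\langle L\theta_b,\phi\rangle$, a centred Gaussian variable of bounded variance. The functions $g$, $g_b$ and $w_b$ are Lipschitz in $\phi$, and $\partial_bg_b=0$. Gaussian integration by parts gives
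\begin{equation}\label{EqIBP}
\partial_t\Phi=\sum_b\E[w_b\,\partial_b(g-g_b)]=\sum_b\E[(g-g_b)(w_b\xi_b-\partial_bw_b)].
\end{equation}

Let $\mathcal H$ be the event that the conclusion of Lemma \ref{LemChains} holds and $\max_b|\xi_b|\leq m^{3/5}$. Then $\PP(\mathcal H^c)\leq2\cdot1000^{-m}$ for large $m$. We always have $0\leq w_b\leq1$ and $|\partial_bw_b|\leq2m+1$. By Cauchy--Schwarz, $\mathcal H^c$ contributes at most $Cm\,16^m1000^{-m/2}$ to \eqref{EqIBP}, which is exponentially small. On $\mathcal H$, the product formula gives the following bounds for a cell of level $k$.
\begin{itemize}
\item If $k<m$, then $w_b\leq m^{-2/3}$ and $|\partial_bw_b|\leq m^{-2/3}(1+m^{1/3})$.
\item If $m\leq k<2m$, each product has at least $m/20$ factors equal to $1-m^{-2/3}$. So $w_b+|\partial_bw_b|\leq Cm\,e^{-m^{1/3}/20}$.
\item If $k=2m$, each product has at least two vanishing factors. So $w_b=\partial_bw_b=0$.
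\end{itemize}
For $k<2m$, the nonnegative function $w_b$ vanishes where $\chi_b=0$, and so does $\partial_bw_b$ almost surely. Hence $|w_b\xi_b-\partial_bw_b|\leq Cm^{-1/15}\mathbf 1_{\chi_b>0}$ on $\mathcal H$ for every cell. Combining \eqref{EqIBP} with \eqref{EqRusso} proves \eqref{EqDiff}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmAll}]
We finish with a block argument, as in \cite{Lupu}. Call $z\in R\Z^2$ open if $\occ^{B(z,10R)}_\alpha>\lambda$ on a circuit of $A(z,R)$. The range of dependence is bounded in units of $R$. By Proposition \ref{PropFinite} and \cite{LSS}, we can fix $R$ so that the open sites dominate a Bernoulli percolation with parameter as close to $1$ as we wish.

For large $N$, a path across $NQ$ on which $\occ^{D_N}_\alpha\leq\lambda$ visits $B(z,R)$ only if $z$ is closed. It thus yields a $*$-path of $cN/R$ closed sites, and this has probability tending to $0$. Since $\lambda$ is arbitrary, $\Lambda_N(\occ^{D_N}_\alpha)\to\infty$ in probability.

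Almost surely there is also an infinite path of open sites $z$ with $B(z,10R)\subset\mathsf H$. The circuits of consecutive sites surround a common point, so they intersect or are nested. As their diameters are bounded, those not surrounded by another one form an unbounded connected set. On this set the occupation field of the loops of diameter at most $20R$ exceeds $\lambda$.
\end{proof}

\end{document}
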